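\documentclass[11pt,reqno]{amsart}

\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}
\setlist{itemsep=0pt,topsep=0.35em,parsep=0pt,partopsep=0pt}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Fb}{\overline{\mathbb{F}}_q}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\sZ}{{}^*\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
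\newcommand{\cE}{\mathcal{E}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\cl}{cl}

\title[Orders of points beyond polynomial bounds]
{Orders of Points on Subvarieties of Abelian Varieties over a Finite Field:\\
Beyond Polynomial Bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let \(X\) be a subvariety of an abelian, or more generally semiabelian,
variety over \(\F_q\). We show that the points \(P\in X(\Fb)\) lying on no
positive-dimensional coset contained in \(X\) satisfy
\[
  \frac{\log\ord(P)}{\log\deg(P)}\longrightarrow\infty
  \qquad(\deg(P)\to\infty).
\]
This is the superpolynomial form of a conjecture of Poonen. For a curve in
its Jacobian, it replaces the elementary bound \(\ord(P)\gg\deg(P)^{1/2}\).
A point of small order satisfies a linear relation with boundedly many of
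its Frobenius conjugates. We pass back and forth between linear and
algebraic relations among these conjugates, removing one Frobenius shift in
each round. The geometric input is a gap principle for heights over
function fields.
\end{abstract}

\maketitle

\section{Introduction}

Let \(A\) be a semiabelian variety over \(\F_q\). Every point
\(P\in A(\Fb)\) has a finite order \(\ord(P)\) and a degree
\(\deg(P)=[\F_q(P):\F_q]\). For a closed subvariety \(X\subseteq A\), let
\(X^\circ\) be the set of points of \(X(\Fb)\) that lie on no translate of a
positive-dimensional algebraic subgroup contained in \(X\). In
characteristic zero, the Manin--Mumford theorem says that only finitely many
such points are torsion. As a substitute over finite fields, Poonen
conjectured that
\begin{equation}\label{eq:poonen}
  \ord(P)\geq q^{c\deg(P)}
  \qquad(P\in X^\circ,\ P\neq0)
\end{equation}
for some \(c=c(X)>0\); see \cite{Voloch2007}.

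For a curve \(\cC\) of genus at least two in its Jacobian, a degree count
gives a square-root bound. Multiplication by \(r\) pulls a fixed very ample
line bundle back to one of degree \(O(r^2)\) on \(\cC\), so \(\cC\) has
\(O(r^2)\) points of order \(r\). Conjugate points have the same order, and
therefore
\begin{equation}\label{eq:sqrt}
  \ord(P)\gg\deg(P)^{1/2}.
\end{equation}
We know of no larger exponent in the literature for general curves in
Jacobians. For curves in \(\Gm^2\), under a mild condition on the equation,
Voloch \cite{Voloch2007} proved that a point \((a,b)\) of large degree \(d\)
has either \(\ord(a)\geq d^{2-\varepsilon}\) or
\(\ord(b)\geq\exp(c_\varepsilon(\log d)^2)\). This gives the exponent
\(2-\varepsilon\). In \cite{Voloch2010} he treated the values of a rational
function on an elliptic curve, at points whose order is small compared with
their degree.

We show that every exponent is attained, in all dimensions and uniformly in
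\(X\). Fix an embedding of \(A\) in a projective space over \(\F_q\).

\begin{theorem}\label{thm:main}
For all integers \(\delta,K\geq1\) there is a number
\(d_0=d_0(A,\delta,K)\) with the following property. Let \(X\subseteq A\) be
cut out by forms of degree at most \(\delta\) over a finite extension \(\F\)
of \(\F_q\). If \(P\in X^\circ\) and \(d=[\F(P):\F]\geq d_0\), then
\[
  \ord(P)>d^K.
\]
\end{theorem}

The cosets have to be removed. For a prime \(\ell\nmid q\), the points of
\(\ell\)-power order in a semiabelian variety have order polynomially
bounded in their degree. Our interest is in the case where \(A\) has a
nonzero abelian part, and we single out two instances.

\begin{corollary}\label{cor:curves}
Let \(K\geq1\).
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.1em]
\item Let \(\cC\) be a smooth projective curve of genus at least two,
embedded in its Jacobian over \(\F_q\). Then \(\ord(P)>\deg(P)^K\) for all
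but finitely many \(P\in\cC(\Fb)\).
\item Let \(\cE\) be an elliptic curve over \(\F_q\), and let
\(f\in\F_q(\cE)\) be nonconstant. For all but finitely many
\(P\in\cE(\Fb)\), either the order of \(P\) or the multiplicative order of
\(f(P)\) exceeds \(\deg(P)^K\).
\end{enumerate}
\end{corollary}

A related problem fixes a variety over \(\Q\) and reduces it modulo a large
prime \(p\). Chang \cite{Chang2013} and Chang, Kerr, Shparlinski and Zannier
\cite{CKSZ2014} studied it for subvarieties of tori, and Kerr, Mello and
Shparlinski \cite{KMS2020} studied variants involving elliptic curves. Their
bounds grow with \(p\), so they do not address large degree in a fixed
characteristic.

Like Voloch's, our argument counts combinations of conjugates. Write \(F\)
for the Frobenius map. If \(\ord(P)\leq d^K\), the pigeonhole principle
produces a relation
\[
  \pm F^{t_1}P\pm\dots\pm F^{t_D}P=0
\]
with \(D\) bounded. The shifts \(F^{t_1},\dots,F^{t_D}\) commute, and in an
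ultraproduct they define an action of \(\Z^D\) on a field. Over a suitable
field of constants we prove two implications. If every subgroup of rank
\(r+1\) supports a linear relation among the conjugates of \(P\), then every
subgroup of rank \(r\) supports algebraic relations. Because the conjugates
have few sums, these algebraic relations force a linear one. Alternating the
two steps lowers the rank to zero, where the conclusion is absurd.

Difference equations were introduced into Manin--Mumford problems by
Hrushovski \cite{Hrushovski2001}, and our counting in the ultraproduct is a
simple case of his coarse pseudofinite dimension \cite{Hrushovski2013}.
Other borrowed ideas are credited where they are used.

Enlarging \(\F_q\) changes \(d\) by a bounded factor and does not affect
Theorem~\ref{thm:main}. Over a finite field, the class of an extension of an
abelian variety by a split torus has finite order. We may therefore assume
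that there is an isogeny
\[
  \pi\colon A\longrightarrow A_0\times\Gm^s
\]
over \(\F_q\), with \(A_0\) an abelian variety. Closed sets and algebraic
subgroups are taken to be reduced. On any perfect field containing
\(\F_q\), the letter \(F\) denotes the automorphism \(x\mapsto x^q\).

\section{A gap principle along Frobenius orbits}

In this section \(B\subseteq L\) are algebraically closed fields containing
\(\F_q\), and \(\tau\) is an automorphism of \(L\) over \(\F_q\) with
\(\tau B=B\). An element \(g=(l,a)\in\Z^2\) acts as \(\tau^lF^a\) on points,
forms and closed sets.

\begin{proposition}\label{prop:invariant}
Let \(Y\subseteq A\) be closed and defined over \(B\), and let
\(P\in Y(L)\setminus A(B)\). Suppose that \(Q(\tau)P\in A(B)\) for a nonzero
Laurent polynomial \(Q\) over \(\Z\). Then there are a finite set
\(E\subset\Z^2\) containing \(0\), and integers \(N\geq1\) and \(j\), such
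that
\[
  S=\bigcap_{g\in E}g(Y-P)
\]
has positive dimension and satisfies \(\tau^NF^jS=S\).
\end{proposition}

This is a weak relative of the structure theorems of Moosa and Scanlon
\cite{MoosaScanlon2004} and of Pink and Roessler \cite{PinkRoessler2004}. We
give a direct proof. It combines a gap principle in the spirit of Mumford
\cite{Mumford1965} with rescaling of heights by Frobenius, a device familiar
from unit equations in positive characteristic \cite{KoymansPagano2017}.

Assume the hypotheses of the proposition, and let \(L'\) be the algebraic
closure of \(B(\tau^lP:l\in\Z)\) in \(L\). Multiplication by a nonzero
integer is finite on \(A\), so the relation \(Q(\tau)P\in A(B)\) and its
shifts show that \(L'\) has finite transcendence degree over \(B\). A choice
of transcendence basis gives the usual function field height \(h\) on
projective spaces over \(L'\); see \cite[Chapters~2 and~3]{Lang1983}. It
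vanishes exactly at the \(B\)-points, is additive under Segre embeddings,
and satisfies \(h(Fx)=qh(x)\). On the points over a fixed finitely generated
extension of \(B\), its values lie in a discrete subgroup of \(\R\).

Embed \(A_0\) over \(\F_q\) by a symmetric very ample line bundle, and embed
\(\Gm\) in \(\PP^1\). For \(x\in A(L')\) put
\[
  h(x)=h(\pi x)=h_0(x)+h_1(x),
\]
where \(h_0\) and \(h_1\) are the heights of the abelian and toric
components. Since \(A_0\) is defined over the constant field, \(h_0(x)\) is
the normalised degree of a pull-back of the line bundle. By the theorem of
the cube it is exactly a quadratic form. Thus \(h\) descends to the
\(\Q\)-vector space \(A(L')/A(B)\). The isogeny splits this space into an
abelian part, on which \(h_0\) is quadratic, and a toric part, on which
\(h_1\) is a norm.

Let \(V\) be the span of the two components of all the points \(gP\),
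\(g\in\Z^2\). It is finite-dimensional, because \(Q(\tau)\) annihilates it
and the Frobenius endomorphism is integral over \(\Z\). The values of \(h\)
on a lattice in \(V\) are discrete, and nonzero away from the origin. By
Minkowski's theorem, \(h_0\) remains positive definite and \(h_1\) remains a
norm on the respective parts of \(V\otimes\R\). We shall use two
consequences.
\begin{enumerate}[label=\textup{(H\arabic*)},leftmargin=3em]
\item We have \(h(\tau^{\pm1}x)\ll h(x)\) for \(x\in V\).
\item For each \(\varepsilon>0\), the set \(\{x\in V:h(x)<q\}\) splits into
finitely many classes such that \(h(x-y)\leq\varepsilon\) whenever \(x\) and
\(y\) are in the same class.
\end{enumerate}

\begin{lemma}\label{lem:gap}
For each \(b\geq1\) there is \(c>0\) with the following property. If
\(g_1,\dots,g_b\in\Z^2\), if \(z_1,\dots,z_b\in A(L')\), and if \(x\) is an
isolated point of \(\bigcap_i(g_iY-z_i)\), then
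\[
  h(x)\leq c\max_i h(z_i).
\]
\end{lemma}

\begin{proof}
First let \(\cZ\) be a constructible subset, over \(B\), of a product of two
projective spaces, with finite fibres over the first factor. We claim that
\(h(y)\ll_{\cZ}h(z)\) for all \((z,y)\in\cZ(L')\). By Noetherian induction,
it suffices to prove this on a dense open subset of an irreducible \(\cZ\),
on which we may assume \(y_0\neq0\). Each ratio \(y_i/y_0\) satisfies an
equation
\[
  \sum_k p_k(z)(y_i/y_0)^k=0,
\]
where the \(p_k\) are forms over \(B\) of a common degree and do not all
vanish on \(\cZ\). Away from their common zeros, Gauss's lemma bounds the
height of the root \(y_i/y_0\) by the height of the coefficient vector,
which is \(O(h(z))\). This proves the claim.

Each \(g_iY\) is cut out by equations of the same number and degrees as
those of \(Y\), with coefficients in \(B\). Let \(\lambda\) denote the list
of all these coefficients, regarded as a parameter. The triples
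\((\lambda,(z_i),x)\) for which \(x\) is isolated in the corresponding
intersection form a constructible set, by semicontinuity of fibre dimension.
Its image under \((\mathrm{id},\pi,\pi)\) has finite fibres over the first
two factors. The lemma follows from the claim, since \(h(\lambda)=0\).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:invariant}]
Let \(J\) be an \(L\)-space of forms of a single degree that cuts out
\(Y-P\) in \(A\). Let \(b-1\) be the dimension of the space of all forms of
that degree. For finite \(E\subset\Z^2\), put \(J_E=\sum_{g\in E}gJ\). Take
\(c\) from Lemma~\ref{lem:gap} and set \(\varepsilon=1/(2c)\).

For each \(l\geq0\) there is a unique \(g_l=(l,a(l))\) with
\[
  1\leq h(g_lP)<q.
\]
By (H1), the differences \(a(l+1)-a(l)\) are bounded. By (H2), there is a
set \(I\subseteq\N\) of positive upper density such that
\(h(g_lP-g_{l'}P)\leq\varepsilon\) for \(l,l'\in I\). Put
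\(\Omega=\{g_l:l\in I\}\). Call a finite set \(E\subset\Z^2\) containing
\(0\) \emph{recurrent} if
\[
  I_E=\{l:g_l+E\subseteq\Omega\}
\]
has positive upper density. The set \(\{0\}\) is recurrent. Choose a
recurrent \(E\) for which \(\dim J_E\) is maximal.

For some \(N\geq1\), the set \(I_E\cap(I_E-N)\) has positive upper density.
On a subset of positive upper density, the bounded quantity \(a(l+N)-a(l)\)
takes a constant value \(j\). With \(\psi=(N,j)\), the set \(E\cup(E+\psi)\)
is therefore recurrent. Maximality gives \(\psi J_E\subseteq J_E\), and
equality holds because the dimensions agree. Hence the zero set \(S\) of
\(J_E\) in \(A\) is invariant under \(\psi\).

Clearly \(0\in S\). Suppose that \(0\) is isolated in \(S\). Choose
\(E'\subseteq E\) with \(0\in E'\), \(|E'|\leq b\) and \(J_{E'}=J_E\), and
take \(l\in I_E\). Apply \(g_l\) to \(S\) and translate by \(x=g_lP\). We
find that \(x\) is isolated in
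\[
  \bigcap_{g\in g_l+E'}\bigl(gY-(gP-x)\bigr).
\]
All these \(g\) lie in \(\Omega\), so \(h(gP-x)\leq\varepsilon\).
Lemma~\ref{lem:gap} now gives \(1\leq h(x)\leq1/2\), a contradiction.
\end{proof}

\section{A short relation among conjugates}

From now on we suppose that Theorem~\ref{thm:main} fails for some \(\delta\)
and \(K\). Take a sequence of counterexamples with \(d\to\infty\), write
\(\F=\F_{q^{m_0}}\) for each of them, and pass to an ultraproduct along a
nonprincipal ultrafilter. We use \L o\'s's theorem, and also countable
saturation: countably many internal sets with the finite intersection
property have a common element.

Let \(L\) and \(\sZ\) be the ultrapowers of \(\Fb\) and \(\Z\). Each
\(u\in\sZ\) defines an automorphism \(\sigma_u\colon x\mapsto x^{q^u}\) of
the algebraically closed field \(L\). These automorphisms commute, and
\(\sigma_1=F\). We obtain a closed set \(X\subseteq A\) over \(L\), a point
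\(P\in X(L)\), and positive hyperintegers \(m_0\), \(d\) and \(n=m_0d\),
with \(d\) infinite. They have the following properties.
\begin{enumerate}[label=\textup{(P\arabic*)},leftmargin=3em]
\item We have \(\sigma_{m_0}X=X\) and \(\sigma_nP=P\), and the points
\(\sigma_{im_0}P\) with \(0\leq i<d\) are distinct.
\item All the points \(\sigma_uP\) lie in an internal group \(G\) with
\(|G|\leq d^C\), where \(C=2K\dim A\).
\item No positive-dimensional algebraic subgroup \(H\) over \(L\) satisfies
\(P+H\subseteq X\).
\end{enumerate}
In (P2), \(G\) is the kernel of multiplication by \(\ord(P)\).

Call a hyperinteger \emph{large} if it is at least \(d^\theta\) for some
real \(\theta>0\). We write \(d^{o(1)}\) for a nonnegative quantity that is
not large. For a closed set \(Y\), the set \(\{u:\sigma_uY=Y\}\) is an
internal subgroup of \(\sZ\). It is therefore an ideal, and in particular it
is closed under greatest common divisors.

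Consider the closed sets \(Y\) with \(P\in Y\subseteq X\) for which there is
a positive \(m\in\sZ\) satisfying
\begin{equation}\label{eq:minimal}
  m_0\mid m\mid n,\qquad n/m\text{ is large},\qquad\sigma_mY=Y.
\end{equation}
The set \(X\) is one of them. By Noetherianity we may fix one, \(Y\), that
is minimal under inclusion, together with a corresponding \(m\). Put
\[
  R=n/m,\qquad U=\{0,m,2m,\dots,n-m\}.
\]
Call \(t\in\sZ\) \emph{moderate} if \(|t|\) is infinite and
\(|t|\leq R^{1/2}\).

\begin{lemma}\label{lem:relation}
There are a finite \(D\geq2\), hyperintegers \(t_1,\dots,t_D\) with moderate
pairwise differences, and signs \(\epsilon_i=\pm1\), such that
\[
  \sum_{i=1}^D\epsilon_i\sigma_{t_i}P=0.
\]
\end{lemma}

\begin{proof}
Put \(w=\lfloor R^{1/4}\rfloor\). Since \(w\) is large, \(\binom wk>|G|\)
for some finite \(k\). Hence two different \(k\)-element subsets of
\(\{w,2w,\dots,w^2\}\) give the same value of \(\sum_t\sigma_tP\). Subtract
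the two sums and cancel the common terms.
\end{proof}

The next lemma is the only place where (P3) is used.

\begin{lemma}\label{lem:one-shift}
Let \(t\) be moderate, and let \(B\subseteq L\) be an algebraically closed
field over which \(Y\) is defined, with \(\sigma_tB=B\). If
\(Q(\sigma_t)P\in A(B)\) for a nonzero Laurent polynomial \(Q\) over \(\Z\),
then \(P\in A(B)\).
\end{lemma}

\begin{proof}
Suppose not, and take \(S\), \(N\) and \(j\) from
Proposition~\ref{prop:invariant} with \(\tau=\sigma_t\). Then \(0\in S\) and
\(P+S\subseteq Y\). The set \(S\) is invariant under \(\sigma_{Nt+j}\). It
is also invariant under \(\sigma_n\), because \(Y\) and \(P\) are. Hence it
is invariant under \(\sigma_v\), where \(v=\gcd(Nt+j,n)\).

Since \(t\) is infinite, \(Nt+j\neq0\), and so \(v\leq NR^{1/2}+|j|\). Put
\(m'=\operatorname{lcm}(m,v)\). Then \(m_0\mid m'\mid n\), and
\(n/m'\geq R/v\) is large. The closed set
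\[
  Y'=\{x\in A:x+S\subseteq Y\}
\]
is invariant under \(\sigma_{m'}\) and satisfies \(P\in Y'\subseteq Y\). By
minimality \(Y'=Y\). Thus \(Y+z\subseteq Y\) for every \(z\in S\), and
Noetherianity gives \(Y+z=Y\). The stabiliser \(H\) of \(Y\) therefore
contains \(S\) and has positive dimension. As
\(P+H\subseteq Y\subseteq X\), this contradicts (P3).
\end{proof}

\section{Sumsets and linearisation}

Fix \(\mathbf t=(t_1,\dots,t_D)\) as in Lemma~\ref{lem:relation}, and let
\(e\in\Gamma=\Z^D\) act on \(L\) as \(\sigma_{e\cdot\mathbf t}\). Write
\[
  P_e=\sigma_{e\cdot\mathbf t}P,\qquad P_E=(P_e)_{e\in E}\in A^E(L)
\]
for \(e\in\Gamma\) and finite \(E\subset\Gamma\). Fix an affine open subset
of \(A\) over \(\F_q\) that contains \(P\), and hence all its conjugates.
Let \(x_1,\dots,x_\nu\) be its coordinate functions.

Let \(\Lambda\) be a subgroup of \(\Gamma\), and let \(B\subseteq L\) be an
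algebraically closed \(\Lambda\)-invariant field. We say that \(P\) is
\begin{itemize}[leftmargin=2.1em]
\item \emph{\(\Lambda\)-algebraic over \(B\)} if, for each \(i\), the family
\((x_i(P_e))_{e\in\Lambda}\) is algebraically dependent over \(B\);
\item \emph{\(\Lambda\)-torsion over \(B\)} if
\(\sum_{e\in E}c_eP_e\in A(B)\) for some finite nonempty
\(E\subseteq\Lambda\) and nonzero integers \(c_e\).
\end{itemize}
For \(\Lambda=0\), each condition says that \(P\in A(B)\). We shall
construct a field over which the first condition always implies the second.

Let \(k_0\) be generated over \(\F_q\) by the \(\Gamma\)-conjugates of the
smallest field of definition of \(Y\). This field is countable, and by
\eqref{eq:minimal} it is fixed pointwise by \(\sigma_u\) for each
\(u\in U\). A \emph{base} is a countable, algebraically closed,
\(\Gamma\)-invariant subfield of \(L\) containing \(k_0\). If \(B\) is a
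base and \(u\in U\), then \(\sigma_{-u}B\) is a base. For a constructible
set \(V\subseteq A^E\), put
\[
  U(V)=\{u\in U:\sigma_uP_E\in V\}.
\]
A base \(B\) is \emph{admissible} if there is a real \(\theta>0\) such that
\(|U(V)|\geq d^\theta\) for every finite \(E\) and every constructible set
\(V\) over \(B\) containing \(P_E\). Taking \(V=\{P\}\) and using (P1), we
see that
\begin{equation}\label{eq:nonconstant}
  P\notin A(B)\qquad\text{for every admissible }B.
\end{equation}

\begin{lemma}\label{lem:admissible}
Let \(B'\) be a base, and let \(\Sigma'\subseteq U\) be an internal set of
large cardinality. Then \(\sigma_{-u}B'\) is admissible for some
\(u\in\Sigma'\).
\end{lemma}

\begin{proof}
Suppose that \(|\Sigma'|\geq d^{2\theta}\). There are only countably many
constructible sets \(V\) over \(B'\) with \(|U(V)|<d^\theta\), and finitely
many of the corresponding sets \(U(V)\) cannot cover \(\Sigma'\). By
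saturation, some \(u\in\Sigma'\) avoids all of them.

Let \(V\) be defined over \(\sigma_{-u}B'\) and contain \(P_E\). Then
\(\sigma_uV\) is defined over \(B'\) and \(u\in U(\sigma_uV)\), so
\(|U(\sigma_uV)|\geq d^\theta\). Subtracting \(u\) modulo \(n\) maps
\(U(\sigma_uV)\) bijectively onto \(U(V)\).
\end{proof}

In particular, admissible bases exist. To choose one we use the classical
ranking argument of differential and difference algebra; see
\cite{Levin2008}. Order the pairs
\((e,i)\in\N^D\times\{1,\dots,\nu\}\) first by \(e_1+\dots+e_D\) and then
lexicographically. Let \(\cD(B)\) be the set of pairs for which \(x_i(P_e)\)
is algebraic over the field generated by \(B\) and the earlier coordinates.
As \(B\) is \(\Gamma\)-invariant, \(\cD(B)\) is stable under translation by
\(\N^D\). By Dickson's lemma, such sets satisfy the ascending chain
condition.

For the rest of this section, fix an admissible base \(B\) for which
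\(\cD(B)\) is maximal, and let \(\theta\) be its exponent. Let
\(W_E\subseteq A^E\) be the locus of \(P_E\) over \(B\), an irreducible
variety. By saturation, there is an internal set \(\Sigma\subseteq U\) with
\(|\Sigma|\geq d^\theta\) that is contained in \(U(V)\) for every \(E\) and
every constructible \(V\ni P_E\) over \(B\). Thus, for each \(u\in\Sigma\),
the point \(\sigma_uP_E\) is generic in \(W_E\) over \(B\).

\begin{lemma}\label{lem:nonconcentration}
Let \(E\subset\Gamma\) be finite, let \(k\geq1\) be finite, and let \(V\) be
a proper closed subset of \(W_E^k\) over \(L\). Then
\[
  |\{(u_1,\dots,u_k)\in\Sigma^k:(\sigma_{u_i}P_E)_{i\leq k}\in V\}|
  \leq|\Sigma|^{k-1}d^{o(1)}.
\]
The bound is uniform when \(V\) ranges over the proper members of an
algebraic family.
\end{lemma}

\begin{proof}
Uniformity is automatic, since a bounded internal function with values in
\(\sZ\) attains its maximum.

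Let \(k=1\), and suppose that \(\Sigma'=\Sigma\cap U(V)\) has large
cardinality. Choose a base \(B'\supseteq B\) over which \(V\) is defined,
and take \(u\in\Sigma'\) from Lemma~\ref{lem:admissible}. The families
\((\sigma_uP_e)_e\) and \((P_e)_e\) satisfy exactly the same algebraic
relations over \(B\). Moreover, \(\cD(\sigma_{-u}B')\) records the
dependences of the first family over \(B'\). Hence
\(\cD(\sigma_{-u}B')\supseteq\cD(B)\), and equality holds by maximality.

Every initial segment of the family \((x_i(\sigma_uP_e))\) therefore has the
same transcendence degree over \(B'\) as over \(B\). This property passes to
subfamilies and to \(\Gamma\)-translates. So \(\sigma_uP_E\) is generic in
\(W_E\) over \(B'\), which contradicts \(\sigma_uP_E\in V\).

For \(k>1\), the points of \(W_E^{k-1}\) whose whole fibre lies in \(V\)
form a proper closed set. Apply induction to this set, and apply the case
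\(k=1\) to each of the remaining fibres.
\end{proof}

\begin{proposition}\label{prop:linearise}
Let \(\Lambda\) be a subgroup of \(\Gamma\). If \(P\) is
\(\Lambda\)-algebraic over \(B\), then \(P\) is \(\Lambda\)-torsion over
\(B\).
\end{proposition}

\begin{proof}
Fix an integer \(k>C/\theta\). For finite nonempty \(E\subset\Gamma\), put
\(W=W_E\), and let \(H\subseteq A^E\) be the connected algebraic subgroup
generated by \(W-W\). We first show that
\begin{equation}\label{eq:span}
  \dim H\leq k\dim W.
\end{equation}
Suppose otherwise. Let \(W^{(j)}\) be the closure of the \(j\)-fold sum
\(W+\dots+W\), with \(W^{(0)}=\{0\}\). If
\(\dim W^{(j)}=\dim W^{(j-1)}\), then \(W^{(j-1)}+w=W^{(j)}\) for every
\(w\in W\). In that case \(H\) stabilises \(W^{(j-1)}\), so
\(\dim H\leq(j-1)\dim W\). The dimensions therefore increase strictly for
\(j\leq k\). The closed set
\[
  Z_j=\{y\in A^E:y-W\subseteq W^{(j-1)}\}
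\]
lies in a translate of \(W^{(j-1)}\), so it does not contain \(W^{(j)}\).

For \((u_1,\dots,u_k)\in\Sigma^k\), put
\(y_j=\sum_{i\leq j}\sigma_{u_i}P_E\). By
Lemma~\ref{lem:nonconcentration}, at least half of these tuples satisfy
\(y_j\notin Z_j\) for all \(1\leq j\leq k\). We count such tuples in a
second way. Because the automorphisms commute, \(y_k\) is determined by the
single element \(\sum_i\sigma_{u_i}P\) of \(G\). Once \(y_j\notin Z_j\) is
known, the point \(\sigma_{u_j}P_E\) must lie in the proper closed subset
\(W\cap(y_j-W^{(j-1)})\) of \(W\). This leaves \(d^{o(1)}\) choices for
\(u_j\), each of which determines \(y_{j-1}\). Consequently
\[
  \tfrac12d^{k\theta}\leq\tfrac12|\Sigma|^k\leq|G|\,d^{o(1)}
  \leq d^{C+o(1)},
\]
contrary to the choice of \(k\). This proves \eqref{eq:span}.

There is nothing to prove if \(\Lambda=0\). Let \(\Lambda\cong\Z^r\) with
\(r\geq1\), and let \(E\subset\Lambda\) be a box of finite side length
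\(M\). For each \(i\), some \(x_i(P_e)\) with \(e\in\Lambda\) is algebraic
over \(B\) and finitely many lexicographically earlier members of its
family. Translating this dependence through the box gives
\(\dim W=O(M^{r-1})\). By \eqref{eq:span}, also \(\dim H=O(M^{r-1})\).

A homomorphism of semiabelian varieties is determined by the maps that it
induces on the toric and abelian parts. Hence \(\Hom(H,A)\) has rank at most
\(4\dim H\dim A\). For large \(M\) this is less than \(|E|=M^r\), so some
nonzero \(c\in\Z^E\) defines a homomorphism \(y\mapsto\sum_ec_ey_e\) that
vanishes on \(H\). This homomorphism is constant on \(W\), and \(W\) has a
\(B\)-point. Therefore \(\sum_ec_eP_e\in A(B)\).
\end{proof}

\section{Half-spaces and a drop in rank}

Call a relation \(\sum_{e\in E}c_eP_e\in A(B)\), with \(E\) finite and
nonempty and all \(c_e\in\Z\) nonzero, \emph{good} if
\((e-e')\cdot\mathbf t\) is moderate for all distinct \(e,e'\in E\).

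We need one standard fact from difference algebra
\cite[Section~4.1]{Levin2008}. Let a finitely generated free abelian group
\(\Lambda_0\) act on \(L\) and preserve a subfield \(B\). For
\(T\subseteq L\), let \(\cl(T)\) be the set of elements whose
\(\Lambda_0\)-conjugates are algebraically dependent over the field
generated by \(B\) and the \(\Lambda_0\)-conjugates of \(T\). Then \(\cl\)
is a pregeometry: it is a closure operator of finite character with the
exchange property. In particular, if \(T\) is finite, any \(|T|+1\) elements
of \(\cl(T)\) have \(\Lambda_0\)-conjugates that are jointly algebraically
dependent over \(B\). We apply \(\cl\) to points through their coordinates.

The compactness argument in the next proof is modelled on Boyle and Lind's
study of expansive subspaces \cite{BoyleLind1997}.

\begin{proposition}\label{prop:drop}
Let \(\Delta\) be a subgroup of \(\Gamma\), let \(B\) be any algebraically
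closed \(\Delta\)-invariant field with \(k_0\subseteq B\subseteq L\), and
let \(r\geq0\). Suppose that
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.1em]
\item there is a good relation over \(B\) supported in \(\Delta\);
\item \(P\) is \(\Lambda\)-torsion over \(B\) for every subgroup
\(\Lambda\subseteq\Delta\) of rank \(r+1\).
\end{enumerate}
Then \(P\) is \(\Lambda\)-algebraic over \(B\) for every subgroup
\(\Lambda\subseteq\Delta\) of rank \(r\).
\end{proposition}

\begin{proof}
We induct on \(r\), for all \(\Delta\) and \(B\) at once. Let \(r=0\). If
the good relation has a single term, then \(P\in A(B)\), because \(B\) is
algebraically closed and \(\Delta\)-invariant. Otherwise choose distinct
\(e,e'\) in its support. Apply (ii) to \(\Z(e-e')\), and then apply
Lemma~\ref{lem:one-shift} with \(t=(e-e')\cdot\mathbf t\). Again
\(P\in A(B)\).

Now let \(r\geq1\), and write \(\Lambda=\Lambda_0\oplus\Z\gamma\) with
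\(\Lambda_0\) of rank \(r-1\). Give \((\Delta/\Lambda_0)\otimes\R\) a
Euclidean norm \(|\cdot|\). For a linear functional \(\xi\) of norm one on
this space, put
\[
  \Delta_\xi=\{e\in\Delta:\xi(e)=0\}\supseteq\Lambda_0.
\]
Let \(B_\xi\) be the algebraic closure of \(B(P_e:e\in\Delta,\ \xi(e)<0)\).
This field is \(\Delta_\xi\)-invariant.

Take a relation \(\sum_{e\in E}c_eP_e\in A(B)\) supported in \(\Delta\),
with nonzero coefficients, and let \(e_0\in E\) maximise \(\xi\). Shifting
by \(-e_0\) and discarding the terms defined over \(B_\xi\) leaves
\begin{equation}\label{eq:leading}
  \sum_{e\in E,\ \xi(e)=\xi(e_0)}c_eP_{e-e_0}\in A(B_\xi).
\end{equation}
If the original relation is good, so is \eqref{eq:leading}. Hence (i) holds
for \(\Delta_\xi\) and \(B_\xi\). Next let \(\Lambda'\subseteq\Delta_\xi\)
have rank \(r\), and choose \(\gamma'\in\Delta\) with \(\xi(\gamma')\neq0\).
By (ii) there is a relation supported in \(\Lambda'\oplus\Z\gamma'\), and
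the corresponding relation \eqref{eq:leading} is supported in \(\Lambda'\).
Hence (ii) holds for \(\Delta_\xi\), \(B_\xi\) and \(r-1\). By induction,
\(P\) is \(\Lambda_0\)-algebraic over \(B_\xi\). In terms of the closure
operator attached to \(\Lambda_0\) and \(B\), this says that
\begin{equation}\label{eq:past}
  P\in\cl\{P_e:e\in\Delta,\ \xi(e)<0\}.
\end{equation}

Only finitely many \(e\) are needed in \eqref{eq:past}, and the same ones
serve for all functionals close to \(\xi\). By compactness of the sphere,
there are a finite set \(E^*\subset\Delta\) and a real \(\eta>0\) such that
\[
  P\in\cl\{P_e:e\in E^*,\ \xi(e)\leq-\eta\}
\]
for every \(\xi\) of norm one. Given \(f\in\Delta\) with \(|f|\) large, take
\(\xi=\langle\,\cdot\,,f\rangle/|f|\) and shift by \(f\). Then \(P_f\) lies
in the closure of points \(P_{f+e}\) with
\[
  |f+e|^2\leq|f|^2-2\eta|f|+|e|^2<|f|^2.
\]
A ball contains only finitely many classes of \(\Delta/\Lambda_0\). By
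induction on \(|f|\), all the points \(P_f\) with \(f\in\Delta\) therefore
lie in the closure of one finite set.

It follows that, for each \(i\) and all large \(M\), the
\(\Lambda_0\)-conjugates of
\[
  x_i(P),\ x_i(P_\gamma),\ \dots,\ x_i(P_{M\gamma})
\]
are algebraically dependent over \(B\). Thus \(P\) is \(\Lambda\)-algebraic
over \(B\).
\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that the theorem fails. Form the ultraproduct of Section~3, and let
\(B\) be the admissible base fixed in Section~4. Lemma~\ref{lem:relation}
provides a good relation over \(B\), supported on the standard basis of
\(\Gamma=\Z^D\).

Let \((\mathrm T_r)\) be the statement that \(P\) is \(\Lambda\)-torsion
over \(B\) for every subgroup \(\Lambda\subseteq\Gamma\) of rank \(r\). The
statement \((\mathrm T_{D+1})\) holds vacuously. If \((\mathrm T_{r+1})\)
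holds, Proposition~\ref{prop:drop} with \(\Delta=\Gamma\) shows that \(P\)
is \(\Lambda\)-algebraic over \(B\) for every \(\Lambda\) of rank \(r\).
Proposition~\ref{prop:linearise} then gives \((\mathrm T_r)\). Descending to
\(r=0\), we obtain \(P\in A(B)\). This contradicts \eqref{eq:nonconstant}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:curves}]
A variety over \(\F_q\) has only finitely many points of bounded degree. A
curve of genus at least two is not a coset, so (i) follows from
Theorem~\ref{thm:main}.

For (ii), let \(X\subset\cE\times\Gm\) be the graph of \(f\), taken away
from the zeros and poles of \(f\). It is not a coset, since no connected
one-dimensional algebraic group surjects onto both \(\cE\) and \(\Gm\).
Apply Theorem~\ref{thm:main} with exponent \(2K\), and use
\(\ord(P,f(P))\leq\ord(P)\ord(f(P))\).
\end{proof}

\begin{remark}
The proof does not give the exponential bound \eqref{eq:poonen}, and we make
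no claim about that bound. It also gives no explicit value of \(d_0\),
because the set \(Y\) and the field \(B\) are chosen by chain conditions
inside an ultraproduct. An explicit superpolynomial bound by this method
would require quantitative versions of both choices.
\end{remark}

\section*{Statement on the use of AI}

The arguments and the text of this paper were produced by an AI system. They
have not been refereed or formally verified.

\end{document}
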